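\documentclass[12pt]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm}

\newcommand{\be}{\beta}
\newcommand{\de}{\delta}
\newcommand{\g}{\gamma}
\newcommand{\ep}{\varepsilon}
\newcommand{\f}{\varphi}
\newcommand{\exn}{{\bf E}\,}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Zb}{\mathbb{Z}}
\newcommand{\gc}{{\mathcal G}}
\newcommand{\ec}{{\mathcal E}}
\newcommand{\cc}{{\mathcal C}}
\newcommand{\dc}{{\mathcal D}}
\newcommand{\ic}{{\mathcal I}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\diam}{\operatorname{diam}}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}
\newtheorem{lemo}{Lemma}
\newtheorem{coro}{Corollary}

\theoremstyle{remark}
\newtheorem{rema}{Remark}

\begin{document}

\title{On the nowhere analyticity of the free energy of the randomly layered
Ising model in the Griffiths phase}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

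\begin{abstract}
We consider the planar Ising model in zero field whose vertical couplings are
constant within each layer and independent and identically distributed from
layer to layer. The aim of the paper is to decide whether the free energy, as a
function of the temperature, is singular throughout the Griffiths interval, which
lies between the critical temperatures of the two extreme non-random models. If
the couplings take two values, with probabilities $1-p$ and $p$, we prove that,
for all $p$ outside a set of Hausdorff dimension zero, the set of points of
non-analyticity is exactly that interval. The same is true for almost every law
on a given finite set, for a Baire generic density, and for the ground state
energy of the random Ising chain in a transverse field. The singularities are
traced to complex zeros of the exponential functional of an associated walk.
\end{abstract}

\section{Introduction}
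\label{Sec1}

This paper deals with the following disordered version of the planar Ising
model, introduced by McCoy and Wu~\cite{MW}. Spins $\sigma_{j,k}=\pm1$ occupy the
sites of an $M\times M$ square. All the horizontal bonds have the same strength
$K>0$. All the vertical bonds joining the rows $j$ and $j+1$ have strength $J_j$,
where $\omega=\{J_j\}_{j\in\Zb}$ is a sequence of independent identically
distributed (i.i.d.) random variables with a law $\mu$ on $[J_-,J_+]$,
$0<J_-<J_+<\infty$. The free energy at the inverse temperature $\be>0$ is the
non-random a.s.\ limit
$$
f_\mu(\be):=\lim_{M\to\infty}\frac1{M^2}\ln\sum_{\sigma}
 \exp\biggl\{\be\sum_{j,k}\bigl(K\sigma_{j,k}\sigma_{j,k+1}
 +J_j\sigma_{j,k}\sigma_{j+1,k}\bigr)\biggr\}.
$$
If $J_j\equiv J$, the only singular point of this function is the root $\be_c(J)$
of the equation $e^{2\be K}\tanh\be J=1$, see~\cite{On}. For $\be$ inside the
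{\em Griffiths interval}
$$
\gc:=[\be_c(J_+),\be_c(J_-)],
$$
a random system in which both extreme values occur contains arbitrarily wide
subcritical strips as well as arbitrarily wide supercritical ones. We will be
interested in whether these rare strips make $f_\mu$ non-analytic at all points
of $\gc$.

Singularities which persist over a range of temperatures were discovered in 1969
by Griffiths~\cite{Gr} for diluted ferromagnets and by McCoy~\cite{Mc69} for the
boundary of the present model. They are singularities in a {\em magnetic field},
and Griffiths' argument rests on the Lee--Yang theorem, which puts the zeros of
the partition function on a fixed curve. Such singularities can be so weak that
all derivatives exist~\cite{DKP}. For the layered model, McCoy~\cite{Mc99}
attributed the phenomenon to zeros in the complex {\em temperature\/} pinching a
whole segment of the real axis; see \cite{SM,Fi,IM} for the physical theory.
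However, no Lee--Yang theorem is available in that variable. Zeros spread over a
two-dimensional region can reach the real axis and still produce a potential
which is analytic on it, so one has to rule out cancellations between the
contributions of different rare strips.

The closest rigorous work is that of Comets, Giacomin and
Greenblatt~\cite{CGG}. They studied the continuum (weak disorder) approximation
underlying the calculations in~\cite{MW} and proved that its free energy is
infinitely differentiable but not analytic at the critical point. In that
approximation the singularity is isolated. They also point out that their
results do not carry over to the lattice model. For the latter, $f_\mu$ is an
integral of Lyapunov exponents over a Fourier parameter. Each of these exponents
is analytic in $\be$ by Ruelle's theorem~\cite{Ru}. Their behaviour for small
values of the parameter was found in \cite{DH,GGG,GG,CGGH}, for a fixed law of
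the matrices. We are not aware of any earlier proof that $f_\mu$ has a
singularity at a non-critical temperature.

We will show that, for a typical law $\mu$, {\em every\/} point of $\gc$ is
singular. The proof applies equally to the ground state energy per site
$e_\mu(h)$ of the quantum chain with the Hamiltonian
$-\sum_jJ_j\sigma^z_j\sigma^z_{j+1}-h\sum_j\sigma^x_j$, for which the Griffiths
interval consists of the fields $h\in[J_-,J_+]$.

Our starting point is the analysis by Borovkov and Vatutin~\cite{BV} of recursive
trees with vertex weights $e^{-S_j}$, where $\{S_j\}$ is a random walk. Two
observations from that paper will be used. The first is that the ancestry of a
vertex is described by a product formula in the probabilities $e^{-S_j}/W_j$,
where $W_j=\sum_{i=0}^je^{-S_i}$, and the reciprocals of these probabilities
follow a random affine recursion. The second is that $W_j$ can be evaluated by a
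Laplace method, being carried by a neighbourhood of the minimum of the walk (this
technique comes from branching processes in random environment,
see~\cite{AGKV}). In our problem, a product of the same kind measures the
influence of distant layers. The Laplace method will be applied at a complex
temperature to a path with {\em two\/} equally deep minima. Their contributions to
$W_j$ can then cancel, and this creates a branch point of the free energy of the
corresponding strip.

Section~\ref{Sec2} is concerned with the dependence of the free energy on $\mu$.
Theorem~\ref{T1} shows that, off criticality, this dependence is analytic. In
particular, the free energy can be expanded in powers of the concentration of
impurities in a non-random model. Lemma~\ref{L3} identifies the coefficients
$c_n(\be)$ of that expansion.

Section~\ref{Sec3} turns to the dependence on $\be$. Theorem~\ref{T2} asserts
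that the singularities of the functions $c_n$ accumulate at every point of $\gc$.
Cancellations are excluded here by a positivity property: continuation around a
short loop can only decrease the free energy of a set of impurities. The main
result of the paper is Theorem~\ref{T3}. It states that, for
$\mu=(1-p)\de_{J_-}+p\de_{J_+}$ and all $p$ outside a set of logarithmic capacity
zero, $f_\mu$ is analytic at $\be$ if and only if $\be\notin\gc$, and that the
same holds for almost all laws on any given finite set. No smallness of the
disorder is assumed. Corollary~\ref{C2} extends this to generic absolutely
continuous laws. We do not know whether the exceptional set of values of $p$ is
empty.

\section{The free energy as a function of the law $\mu$}
\label{Sec2}

\subsection{The basic properties of the free energy}

We will rely on two classical formulae. Put $\mathsf c:=\cosh2\be K$ and
$\mathsf s:=\sinh2\be K$. The first formula, due to McCoy and Wu~\cite{MW} (see
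also \cite{SM} and Appendix~A of~\cite{CGG}), is
\begin{equation}
f_\mu(\be)=\exn\ln(2\cosh\be J_0)+\frac1{2\pi}\int_0^\pi L(\theta)\,d\theta ,
\label{MW}
\end{equation}
where $L(\theta)$ is the top Lyapunov exponent of the i.i.d.\ matrices
$$
T_j:=\begin{pmatrix}1&0\\0&\tanh^2\be J_j\end{pmatrix}
\begin{pmatrix}\mathsf c-\mathsf s\cos\theta&\mathsf s\sin\theta\\
\mathsf s\sin\theta&\mathsf c+\mathsf s\cos\theta\end{pmatrix}.
$$
(The matrices in these references differ from $T_j$ by a conjugation and a scalar
factor, which is accounted for in the first term of~\eqref{MW}.) The second
formula \cite{LSM,Pf} says that the ground state energy of a finite quantum chain
with free ends is minus the sum of the singular values of the bidiagonal matrix
with diagonal entries $h$ and off-diagonal entries $J_j$.

To treat both models at once, we write $\be$ also for the field $h$, and define
\begin{align*}
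a&:=\frac{e^{-\be K}\cosh\be J}{\sqrt{2\mathsf s}},&
b&:=\frac{e^{\be K}\sinh\be J}{\sqrt{2\mathsf s}},&
\f(z)&:=\operatorname{arsinh}z&&\text{(planar model)},\\
a&:=\be,& b&:=J,& \f(z)&:=z&&\text{(quantum chain)}.
\end{align*}
In either case the function $\xi(J,\be):=2\ln(b/a)$ is strictly increasing in
$J$, its derivative $\partial_\be\xi$ is non-zero and of constant sign, and
$$
\gc=\{\be:\ \xi(J_-,\be)\le0\le\xi(J_+,\be)\}.
$$
The values of $a,b,\xi$ at $J=J_j$ are denoted by $a_j,b_j,\xi_j$. Introduce the
walk
$$
S_0:=0,\qquad S_{j+1}-S_j:=\xi_j,\quad j\in\Zb,
$$
and its drift $m_\mu(\be):=\int\xi(J,\be)\,\mu(dJ)$. The unique zero of $m_\mu$
is the critical point of~\cite{MW,Pf}. Finally, let $B$ be the operator on
$\ell^2(\Zb)$ given by
$$
(Bx)_j:=a_jx_j-b_jx_{j+1},
$$
and let $B_M$ be the restriction of its matrix to $[-M,M]^2$. The symbol $\top$
will denote transposition without complex conjugation, and $c,C$ will be positive
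constants whose values may change from line to line.

For $\ep\in(0,1]$ consider the recursion
\begin{equation}
X_{j+1}=\ep^2+\frac{b_j^2X_j}{a_j^2+X_j}\,.
\label{ric}
\end{equation}
It preserves the interval $[\ep^2,C_0]$, where $C_0:=1+\max_Jb^2$. Setting
$$
\alpha_j:=\frac{\ep^2}{X_{j+1}},\qquad \alpha_j':=\frac{X_j}{a_j^2+X_j},
$$
we find by direct calculation that
\begin{equation}
\frac{\partial\ln X_{j+1}}{\partial\ln X_j}=(1-\alpha_j)(1-\alpha_j'),\qquad
\frac{1-\alpha_j}{1-\alpha'_j}=e^{\xi_j}\frac{X_j}{X_{j+1}}\,.
\label{der}
\end{equation}
In particular, in the variable $\ln X$ the recursion is a contraction with the
coefficient $1-\ep^2/C_0$. Therefore it has a unique two-sided solution in
$[\ep^2,C_0]$. Unless stated otherwise, $X_j$ denotes that solution; it depends
only on the $J_i$ with $i<j$. Put
$$
w(\ep):=\frac{\f'(i\ep)}{\pi},\qquad
G(\omega):=\int_0^1\ln(a_0^2+X_0)\,w(\ep)\,d\ep,\qquad F_\mu(\be):=\exn G(\omega).
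$$
Thus $w(\ep)=\pi^{-1}(1-\ep^2)^{-1/2}$ for the planar model and $w(\ep)=\pi^{-1}$
for the chain. The function $G$ is bounded.

\begin{lemo}
\label{L1}
For the planar model $f_\mu=F_\mu+\frac12\ln(8\mathsf s)$, and for the quantum
chain $e_\mu+F_\mu$ is analytic on $(0,\infty)$. In both cases $F_\mu(\be)$ is
jointly continuous in $\be$ and $\mu$ $($for weak convergence$)$, and is analytic
in $\be$ outside $\gc$.
\end{lemo}

\begin{proof}
The tridiagonal matrix $\ep^2+B_M^\top B_M$ has the off-diagonal entries
$-a_jb_j$ and the diagonal entries $\ep^2+a_j^2+b_{j-1}^2$, the last term being
absent for $j=-M$. Gaussian elimination gives
\begin{equation}
\det(\ep^2+B_M^\top B_M)=\prod_{j=-M}^M\bigl(a_j^2+X_j^{(M)}\bigr),
\label{piv}
\end{equation}
where $X_j^{(M)}$ solves \eqref{ric} with $X^{(M)}_{-M}=\ep^2$. For a continuous
function $\chi$ on $[0,\infty)$, the normalized trace of $\chi(B_M^\top B_M)$
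converges a.s.\ to the mean diagonal entry $\exn\chi(B^\top B)_{00}$. This
follows from the ergodic theorem for polynomials, and by uniform approximation in
general. So \eqref{piv} and the contraction property yield
$$
\ell(\ep):=\exn\ln(a_0^2+X_0)=\exn\bigl[\ln(\ep^2+B^\top B)\bigr]_{00},
$$
and hence
\begin{equation}
F_\mu=\exn\psi(B^\top B)_{00},\qquad \psi(x):=\int_0^1\ln(\ep^2+x)\,w(\ep)\,d\ep .
\label{dos}
\end{equation}
Approximating $\psi$ by polynomials, we obtain the joint continuity. If
$\be\notin\gc$, then $\max_Jb/a<1$ or $\max_Ja/b<1$, so that $B^{-1}$ exists and
is bounded uniformly in $\omega$. As $\psi$ is holomorphic for $\re x>0$,
analyticity at $\be$ follows from \eqref{dos} by the holomorphic functional
calculus. The same argument applies, for all $\be$, to $e_\mu+F_\mu$, because
$e_\mu=-\exn[(B^\top B)^{1/2}]_{00}$ and, for the chain,
$$
\sqrt x-\psi(x)=\text{const}+\frac1\pi\int_1^\infty\ln(1+x\ep^{-2})\,d\ep
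$$
is holomorphic for $\re x>-1$.

Now consider the planar model and let $\ep=\sin(\theta/2)$. The positive matrices
$$
N_j:=\begin{pmatrix}a_j^2&1\\ \ep^2a_j^2&\ep^2+b_j^2\end{pmatrix}
$$
map $(1,X_j)^\top$ to $(a_j^2+X_j)(1,X_{j+1})^\top$, so their top Lyapunov
exponent is $\ell(\ep)$. One checks that
$$
\frac{2\mathsf s\,N_j}{\cosh^2\be J_j}
=P_1\begin{pmatrix}1&0\\0&\tanh^2\be J_j\end{pmatrix}P_2,
$$
where
$$
P_1:=\begin{pmatrix}1&-2\mathsf s\\ \ep^2&e^{2\be K}-2\mathsf s\ep^2\end{pmatrix},\qquad
P_2:=\begin{pmatrix}e^{-2\be K}&2\mathsf s\\0&1\end{pmatrix}.
$$
The diagonal entries of $P_2P_1$ are $\mathsf c\mp\mathsf s\cos\theta$. Its
off-diagonal entries are $4\mathsf s^2(1-\ep^2)$ and $\ep^2$, with the product
$\mathsf s^2\sin^2\theta$. Thus a diagonal matrix conjugates $P_2P_1$ to the
second factor of $T_j$, and
$L(\theta)=\ell(\ep)+\ln(2\mathsf s)-2\exn\ln\cosh\be J_0$. It remains to
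substitute this into \eqref{MW} and note that $d\theta/(2\pi)=w(\ep)\,d\ep$.
\end{proof}

From now on we can work with $F_\mu$ only. The contraction coefficient of
\eqref{ric} tends to one as $\ep\to0$, and we need a bound for the influence of
distant layers which survives the integration in $\ep$.

\begin{lemo}
\label{L2}
If the sequences $\omega$ and $\omega'$ coincide on $[-n,0]$, $n\ge0$, then
$$
|G(\omega)-G(\omega')|\le
\int_0^1\biggl|\ln\frac{a_0^2+X_0(\omega)}{a_0^2+X_0(\omega')}\biggr|\,w(\ep)\,d\ep
\le Ce^{-|S_{-n}|/4},
$$
where $C$ can be chosen the same for all $\be$ from a compact subset of
$(0,\infty)$.
\end{lemo}

\begin{proof}
Start \eqref{ric} from an arbitrary $X_{-n}\in[\ep^2,C_0]$ and put
$\Pi:=\prod_{j=-n}^{-1}(1-\alpha_j)$, $\Pi':=\prod_{j=-n}^{-1}(1-\alpha'_j)$. By
\eqref{der}, the ratio of these products telescopes:
$\Pi/\Pi'=e^{-S_{-n}}X_{-n}/X_0$. Since $\Pi,\Pi'\le1$,
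$$
\frac{\partial\ln X_0}{\partial\ln X_{-n}}=\Pi\,\Pi'
\le\min\Bigl\{\frac{\Pi}{\Pi'},\frac{\Pi'}{\Pi}\Bigr\}^{1/4}
\le\bigl(C_0\ep^{-2}e^{-|S_{-n}|}\bigr)^{1/4}.
$$
The range of $\ln X_{-n}$ has length $\ln(C_0\ep^{-2})$, and $\ln(a_0^2+X_0)$ is a
1-Lipschitz function of $\ln X_0$. As $\ep^{-1/2}\ln(C_0\ep^{-2})w(\ep)$ is
integrable, the lemma follows.
\end{proof}

\begin{rema}
If one drops $X_j$ from the denominator in \eqref{ric}, then $Y_j=X_j/\ep^2$
becomes the chain $Y_{j+1}=1+e^{\xi_j}Y_j$ from~\cite{BV}. For $Y_0=1$ one gets
$\alpha_{j-1}=e^{-S_j}/W_j$, which is the probability that the $j$th vertex of the
recursive tree is an ancestor of a given later vertex. These events are
independent given the weights, and the product $\Pi$ is the analogue of the
probability that none of them occurs.
\end{rema}

For a single Lyapunov exponent, analyticity in the probabilities was proved by
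Peres~\cite{Pe}. Lemma~\ref{L2} gives it for the whole integral.

\begin{theo}
\label{T1}
Let $I\subset(0,\infty)$ be a compact interval and $m_0>0$. Let $\mu_0,\mu_1$ be
laws on $[J_-,J_+]$ whose drifts are either both $\le-m_0$ on $I$ or both
$\ge m_0$ on $I$, and put $\mu_p:=(1-p)\mu_0+p\mu_1$. Then $F_{\mu_p}(\be)$
extends to a bounded continuous function on $U\times I$, holomorphic in $p$, where
$U\supset[0,1]$ is an open ellipse. The ellipse and the bound do not depend on
$\mu_0,\mu_1$.
\end{theo}

\begin{proof}
Assume that the drifts are negative; otherwise replace $\de$ by $-\de$ in the
exponents below. As $\xi$ is bounded, there is a $\de\in(0,1/4]$, not depending on
$\mu_0,\mu_1$, such that $\int e^{\de\xi}d\mu_i\le1-m_0\de/2$ on $I$, $i=0,1$. On
$$
U:=\{p\in\mathbb C:\ |p|+|1-p|<1+m_0\de/2\}
$$
the complex measure $\mu_p$ has unit mass and satisfies
$\int e^{\de\xi}d|\mu_p|\le q:=1-m_0^2\de^2/4$.

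Fix a $J_*\in[J_-,J_+]$, and let $G_n(\omega)$ be the value of $G$ on the sequence
obtained from $\omega$ by setting $J_j:=J_*$ for all $j<-n$. Then $G_n\to G$
boundedly. The integral $F^{(n)}(p,\be)$ of $G_n$ with respect to
$\mu_p^{\otimes(n+1)}$ is a polynomial in $p$, continuous in $\be$. By
Lemma~\ref{L2}, $|G_{n+1}-G_n|\le Ce^{\de(\xi_{-n}+\dots+\xi_{-1})}$, and so
$|F^{(n+1)}-F^{(n)}|\le Cq^n$ on $U\times I$. The uniform limit of $F^{(n)}$ is
the required extension.
\end{proof}

\begin{coro}
\label{C1}
Let $\mu_p=(1-p)\de_{J_-}+p\de_{J_+}$. For each $\be>0$, the function
$p\mapsto F_{\mu_p}(\be)$ is analytic at all points of $[0,1]$ except possibly the
one where $m_{\mu_p}(\be)=0$.
\end{coro}

\subsection{The case of sparse impurities}
\label{Sec22}

Fix a compact interval $I$ in the interior of $\gc$, with midpoint $\be_0$. Let
$J_*$ be one of the values $J_\pm$ and $J^*$ the other one. Let $\nu$ be a
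finitely supported law on $[J_-,J_+]\setminus\{J_*\}$ with $\nu\{J^*\}>0$, and put
$$
\mu_p:=(1-p)\de_{J_*}+p\nu .
$$
Since $\xi(J_*,\cdot)$ has no zeros on $I$, Theorem~\ref{T1} shows that, for small
$p$,
\begin{equation}
F_{\mu_p}(\be)=\sum_{n=0}^\infty c_n(\be)p^n,\qquad\be\in I.
\label{vir}
\end{equation}

By a {\em configuration\/} we mean a finite set $A\subset\Zb$ whose points carry
marks from the support of $\nu$. Subsets inherit the marks, and $\nu(A)>0$ denotes
the product of their $\nu$-probabilities. We identify $A$ with the sequence
$\omega$ which equals the marks on $A$ and $J_*$ elsewhere, and write $G(A)$,
$B_A$ accordingly. Put
$$
H_A:=\begin{pmatrix}0&B_A^\top\\B_A&0\end{pmatrix},\qquad
D_A(\be,z):=\det\bigl[1+(H_A-H_\emptyset)(H_\emptyset-z)^{-1}\bigr].
$$
The operator $H_A-H_\emptyset$ has rank at most $2|A|$, so the determinant is
defined for $z$ outside the spectrum of $H_\emptyset$. For $\be\in I$ that
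spectrum is $\pm[\,|a-b|,a+b\,]$, where $a\ne b$ are taken at $J=J_*$. Outside it,
the zeros of $D_A(\be,\cdot)$ are the eigenvalues of $H_A$. Note that
\begin{equation}
D_A(\be,0)\neq0,\qquad\be\in I.
\label{nz}
\end{equation}
Indeed, a non-zero solution of $B_Ax=0$ or $B_A^\top x=0$ is a geometric
progression with the same ratio near $+\infty$ and near $-\infty$, and so does not
belong to $\ell^2$.

Define the excess free energy of $A$ and its connected part by
$$
\ec_A(\be):=\int_0^1\ln D_A(\be,i\ep)\,w(\ep)\,d\ep,\qquad
\Phi_A:=\sum_{A'\subset A}(-1)^{|A\setminus A'|}\ec_{A'} .
$$

\begin{lemo}
\label{L3}
For $\be\in I$ one has $D_A(\be,i\ep)=D_A(\be,-i\ep)>0$ and, for $n\ge1$,
\begin{equation}
c_n(\be)=\sum_{A:\,|A|=n,\ \min A=0}\nu(A)\,\Phi_A(\be),\qquad
|\Phi_A(\be)|\le C_ne^{-c\diam A},
\label{cl}
\end{equation}
where $C_n$ and $c>0$ depend neither on $A$ nor on $\be$.
\end{lemo}

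\begin{proof}
Let $H_{A,M}$ be built from $B_{A,M}$ in the same way as $H_A$ from $B_A$. For
large $M$,
$$
\frac{\det(\ep^2+B_{A,M}^\top B_{A,M})}{\det(\ep^2+B_{\emptyset,M}^\top B_{\emptyset,M})}
=\det\bigl[1+(H_A-H_\emptyset)(H_{\emptyset,M}\mp i\ep)^{-1}\bigr].
$$
The right-hand side tends to $D_A(\be,\pm i\ep)$, because the resolvents converge
strongly. To the left-hand side we apply \eqref{piv}. The factors with $j<\min A$
cancel, and by the contraction property the ratios of those with $j>\max A$ tend
to one geometrically in $j$, uniformly in $M$. So the limit is positive, and its
logarithm is the sum over $j\in\Zb$ of the differences between the values of
$\ln(a_j^2+X_j)$ for $A$ and for $\emptyset$. Lemma~\ref{L2} allows us to integrate
this series term by term:
\begin{equation}
\ec_A=\sum_{j\in\Zb}\bigl[G(A-j)-G(\emptyset)\bigr].
\label{EA}
\end{equation}

Put $\widehat G(A):=\sum_{A'\subset A}(-1)^{|A\setminus A'|}G(A')$. This vanishes
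unless $A\subset(-\infty,0]$. Let $|A|=n$ and $\min A=-k\le0$. For every
$A'\subset A$, all but at most $n$ steps of the walk are equal to $\xi(J_*,\be)$.
Pairing the subsets which differ only at $-k$ and using Lemma~\ref{L2}, we get
\begin{equation}
|\widehat G(A)|\le C_ne^{-ck}.
\label{hat}
\end{equation}
Since $G(A)=\sum_{A'\subset A}\widehat G(A')$, the polynomials from the proof of
Theorem~\ref{T1} are
$$
F^{(k)}(p,\be)=\sum_{A\subset[-k,0]}p^{|A|}\nu(A)\widehat G(A).
$$
They converge uniformly in a complex neighbourhood of $p=0$, whence
$c_n=\sum_{|A|=n}\nu(A)\widehat G(A)$. The series converges absolutely by
\eqref{hat}, so we may group together the translates of each configuration. By
\eqref{EA}, $\sum_j\widehat G(A-j)=\Phi_A$. Only the terms with $j\ge\max A$
contribute to this sum, and so the bound in \eqref{cl} follows from~\eqref{hat}.
\end{proof}

\section{The singularities in the temperature}
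\label{Sec3}

\subsection{The branch points of the coefficients $c_n$}

We keep the notation and assumptions of Subsection~\ref{Sec22}. Our goal here is
the following statement.

\begin{theo}
\label{T2}
There is no disc centred at $\be_0$ to which all the functions $c_n$, $n\ge1$,
extend holomorphically.
\end{theo}

Informally, $\ec_A$ is the sum of the values of $\f$ over the positive spectrum
of $H_A$, less the same sum for $H_\emptyset$. When $\be$ goes around a loop, the
eigenvalues are permuted, as in the level crossings of Bender and Wu~\cite{BW}. If
a positive eigenvalue comes back negative, the sum decreases, and nothing can make
it increase. (The same remark is the classical way to see that a sum of square
roots of positive non-square integers is irrational.) The proof of the theorem is
divided into three lemmas. They provide a loop which changes the sign of an
eigenvalue, keep the eigenvalues away from the continuous spectrum, and make the
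continuation uniform in $A$.

Let $g>0$ be the value of $|a-b|$ at $(J_*,\be_0)$. Choose an open disc $V$ centred
at $\be_0$, with $V\cap\R\subset I$, in which the functions $a,b,\xi$ are
holomorphic and, for some $\Lambda>0$ and all $A$,
\begin{equation}
\|H_A(\be)-H_A(\be_0)\|\le\Lambda|\be-\be_0|\le\tfrac14\min\{g,1\}.
\label{lip}
\end{equation}
Then $D_A$ is holomorphic in $V\times\Delta$, where $\Delta:=\{z:|\re z|<g/2\}$.
By a {\em loop\/} we will mean a circle $\g(s)$, $0\le s\le1$, which is tangent to
the real axis and is traversed once starting from the point of tangency.

\begin{lemo}
\label{L4}
There is an $R<\infty$ with the following property. For every sufficiently large
$N$ and every countable set $\Sigma\subset\mathbb C$, one can find a configuration
$A$ with $|A|=3N$, a loop $\g$ in $\{|\be-\be_0|\le R/N\}\setminus\Sigma$ and a
continuous function $z(s)\in\Delta$ such that
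$$
D_A(\g(s),z(s))=0,\quad 0\le s\le1,\qquad z(1)=-z(0).
$$
\end{lemo}

\begin{proof}
Reversing the order of the rows and of the columns of $B$ interchanges the roles
of $a$ and $b$ (up to sign), changes $\xi$ to $-\xi$ and preserves the spectrum of
$H_A$. So we may assume that
$$
\xi(J_*,\be_0)=-x<0,\qquad \xi(J^*,\be_0)=y>0 .
$$
As $\partial_\be\xi$ is of constant sign,
$\kappa:=\partial_\be\xi(J^*,\be_0)+(y/x)\,\partial_\be\xi(J_*,\be_0)\ne0$. Put
$$
R:=\frac{x+1+2\pi}{|\kappa|},\qquad k:=N+\lfloor Ny/x\rfloor,\qquad l:=k+2N,
$$
and let $A$ consist of the integer points of $[0,N)\cup[k,l)$, all marked by
$J^*$. At $\be=\be_0$, the path $\{S_j\}$ descends to $S_0=0$, climbs to $S_N=Ny$,
descends to $S_k=:s_N\in[0,x)$, climbs to $S_l=2Ny+s_N$ and then descends forever.

Let $\be=\be_0+\tau/N$. All the estimates below are uniform in complex $\tau$ with
$|\tau|\le R$. Each step of the walk differs from its value at $\be_0$ by
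$O(1/N)$, and
$$
S_k=s_N+\kappa\tau+O(1/N).
$$
Direct multiplication shows that $B_A$ has a bounded inverse with the entries
$a_j^{-1}e^{(S_j-S_i)/2}{\bf 1}\{i\le j\}$ in the positions $(i,j)$. Hence
$$
e^{-S_l/2}B_A^{-1}=uv^\top+Q,
$$
where
$$
u_i:=e^{-S_i/2}{\bf 1}\{i\le k+N\},\qquad
v_j:=a_j^{-1}e^{(S_j-S_l)/2}{\bf 1}\{j\ge k+N\},
$$
and $Q$ retains the entries with $i\le j<k+N$ or $k+N<i\le j$. For such pairs one
has, at $\be=\be_0$,
$$
S_j-S_i\le\min\bigl\{Ny+x,\ 3N(x+y)-x(j-i)\bigr\},
$$
whereas $S_l\ge2Ny$. Therefore, for large $N$ and $d=j-i$,
$$
|Q_{ij}|\le C\min\bigl\{e^{-Ny/2+Cd/N},\ e^{CN-xd/4}\bigr\}.
$$
Using the first bound for $d\le C'N$ and the second one for $d>C'N$, with a large
constant $C'$, we see that $\|Q\|\le\sum_{d\ge0}\sup_i|Q_{i,i+d}|\to0$ as
$N\to\infty$.

Now we apply the Laplace method. The sum $u^\top u=\sum_{i\le k+N}e^{-S_i}$
consists of geometric progressions issuing from the two minima $0$ and $k$, and
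$v^\top v$ consists of those issuing from the maximum $l$. So $\|u\|$ and $\|v\|$
are bounded, and
\begin{equation}
u^\top u=C_1\bigl(1+e^{-s_N-\kappa\tau}\bigr)+o(1),\qquad v^\top v=C_2+o(1),
\label{lap}
\end{equation}
where $C_1=1+\sum_{r\ge1}(e^{-rx}+e^{-ry})$ and $C_2>0$ are constants.

The zeros of $1+e^{-s_N-\kappa\tau}$ are simple and form a vertical progression
with step $2\pi/|\kappa|$. One of them is $\tau_0:=-s_N/\kappa+i\pi/|\kappa|$. For
$t\in[-1,1]$, let $\tau$ run over the circle of radius $\pi/|\kappa|$ centred at
$\tau_0+t/|\kappa|$. This circle lies in $\{|\tau|\le R\}$ and defines a loop
$\g$. Each point belongs to at most two of these loops, so we can choose $t$ for
which $\g$ avoids $\Sigma$. The circle surrounds $\tau_0$ and no other zero, and
stays at a distance at least $(\pi-1)/|\kappa|$ from all of them. By \eqref{lap},
the function $\lambda:=(u^\top u)(v^\top v)$ is bounded away from zero on $\g$ and
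winds once around the origin.

We have
$$
e^{-S_l}(B_A^\top B_A)^{-1}=T+o(1),\qquad T:=(v^\top v)\,uu^\top,
$$
in the operator norm. The rank one operator $T$ has the eigenvalue $\lambda$, and
its resolvent $(\zeta-T)^{-1}=\zeta^{-1}\bigl(1+T/(\zeta-\lambda)\bigr)$ is
uniformly bounded on the circle $|\zeta-\lambda|=|\lambda|/2$. So, for large $N$,
the operator on the left has exactly one eigenvalue $\widetilde\lambda$ inside
that circle. It is continuous on $\g$ and also winds once around the origin. A
continuous branch of $z:=e^{-S_l/2}\widetilde\lambda^{-1/2}$ therefore changes its
sign along $\g$. It is exponentially small, and it is an eigenvalue of $H_A$
because $z^2\neq0$ is an eigenvalue of $B_A^\top B_A$.
\end{proof}

For complex $\be$ the operators $H_A$ are not normal, and \eqref{lip} does not
bound the speed of their eigenvalues. The next lemma serves as a substitute.

\begin{lemo}
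\label{L5}
Let $H(t)$, $|t|<2\rho$, be a holomorphic family of bounded operators on a Hilbert
space, with $H(0)$ self-adjoint and $\|H(t)-H(0)\|\le\eta$. Assume that the
spectral projection $P$ of $H(0)$ for the interval $[z_0-10\eta,z_0+10\eta]$,
$z_0\in\R$, has rank at most $r$. Let $t(s)$, $0\le s\le1$, be a path in
$\{|t|\le\rho\}$, and let $z(s)$ be a continuously varying point of the spectrum
of $H(t(s))$ with $\re z(0)=z_0$ and $|\re z(1)-z_0|\ge3\eta$. Then the length of
the path is at least $c(r)\rho$, where $c(r)>0$ depends only on $r$.
\end{lemo}

\begin{proof}
We may assume that $\rho=\eta=1$ and $z_0=0$. The operator $H(0)+20P$ has no
spectrum in $(-10,10)$. Hence $\|(H(t)+20P-z)^{-1}\|\le1$ for $|t|<2$, $|z|<8$. In
this domain the holomorphic function
$$
d(t,z):=\det\bigl[1-20P(H(t)+20P-z)^{-1}\bigr]
$$
is bounded by $21^r$ and vanishes exactly on the spectrum of $H(t)$. Further,
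$\|(H(t)-2i)^{-1}\|\le1$, so that
$$
|d(t,2i)|^{-1}=\bigl|\det\bigl[1+20P(H(t)-2i)^{-1}\bigr]\bigr|\le21^r .
$$
The holomorphic functions on $\{|z|<8\}$ which satisfy these two bounds form a
compact family, and each of them has no zeros on some circle $|z|=\varrho$,
$2<\varrho<3$. By compactness, the circle can always be chosen so that the modulus
of the function on it is at least some $c'(r)>0$. Choose it for $d(t(0),\cdot)$.
Since $|z(0)|\le1$ and $|z(1)|\ge3$, the point $z(s)$ lies on that circle for some
$s$. By Cauchy's inequality $|\partial_td|\le21^r$ for $|t|\le1$, and therefore
$21^r|t(s)-t(0)|\ge c'(r)$.
\end{proof}

Denote by $\dc_n$ the countable set of all the products $D=D_{A_1}\cdots D_{A_m}$
with $|A_1|+\dots+|A_m|\le n$. We will need three properties of these functions.

(a) The zeros of $D(\be,\cdot)$ in $\Delta$ are the eigenvalues of the direct sum
of the operators $H_{A_i}(\be)$. This sum satisfies \eqref{lip}, so the zeros lie
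in $\{|\im z|\le1/4\}$. For real $\be$ they are real and, by \eqref{nz}, non-zero.
At $\be=\be_0$ the sum is a perturbation of rank at most $2n$ of an operator with
no spectrum in $(-g,g)$. So its spectral projection for that interval has rank at
most $2n$.

(b) The set $\dc_n$ is compact for the locally uniform convergence in
$V\times\Delta$. Indeed, $D_A$ is a determinant of order at most $3|A|$, formed
from the entries of $H_A-H_\emptyset$ and those entries of $(H_\emptyset-z)^{-1}$
which connect the points of $A\cup(A+1)$. The latter are translation invariant and
tend to zero with the distance, locally uniformly in $(\be,z)$. From any sequence
of configurations of bounded size one can select a subsequence along which the
marks are constant and each gap between consecutive points is either constant or
tends to infinity. Along it, $D_A$ converges to the product of the determinants
of the resulting clusters.

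(c) By (a) and the Weierstrass preparation theorem, all the zeros of $D$ in
$V\times\Delta$, except for a discrete set, have a neighbourhood in which $D$ is
the product of a non-vanishing function and a power of $z-\zeta(\be)$, with a
holomorphic $\zeta$. From now on, $\Sigma$ denotes the countable set of the
$\be$-coordinates of the exceptional zeros of all $D\in\bigcup_n\dc_n$.

\begin{lemo}
\label{L6}
Let $R$ be fixed and $N$ sufficiently large, and let $\g$ be a loop in
$\{|\be-\be_0|\le R/N\}\setminus\Sigma$ starting at $\be_1\in\R$. Then the
following statements hold for all configurations with $|A|\le3N$.

{\rm(i)} The function $\ec_A$ can be continued analytically along $\g$. Its
element at $\g(s)$ is holomorphic and bounded by $C$ in the disc
$|\be-\g(s)|<\varrho$, where $C$ and $\varrho>0$ depend neither on $A$ nor on $s$.

{\rm(ii)} The final element $\widetilde\ec_A$ satisfies
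$\widetilde\ec_A(\be_1)\le\ec_A(\be_1)$. The inequality is strict if
$D_A(\g(s),\cdot)$ has a continuously varying zero $z(s)\in\Delta$ with
$z(1)=-z(0)$.
\end{lemo}

\begin{proof}
Fix a $D\in\dc_{3N}$ and let
$Z:=\{(s,z)\in[0,1]\times\Delta:\ D(\g(s),z)=0\}$. By (c), near each of its points
$Z$ is the graph of a single continuous function of $s$. So $Z$ splits into
disjoint maximal trajectories. We call a trajectory {\em inner\/} if it meets the
imaginary axis.

First we show that inner trajectories stay in $\{|\re z|<g/4\}$. Put $\rho:=R/N$
and $\eta:=2\Lambda\rho$. The interval $(0,g/4)$ contains at least $c_*N$ disjoint
closed intervals of length $20\eta$, where $c_*>0$ depends only on $g,\Lambda,R$.
By (a), at least half of them contain no more than $r:=\lceil12/c_*\rceil$
eigenvalues at $\be=\be_0$. If the real part of a trajectory ran over $[0,g/4]$,
then Lemma~\ref{L5} would apply to each of these intervals, on disjoint arcs of
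$\g$. The length of $\g$ would then be at least $c_*Nc(r)\rho/2$, which exceeds
$2\pi\rho$ for large $N$. The same argument applies to $[-g/4,0]$. Note that the
lower bound on $N$ needed here does not depend on $D$.

Thus inner trajectories remain in a compact subset of $\Delta$ and are defined on
the whole of $[0,1]$. They are determined by their initial values, so there are
finitely many of them. Define a function $\chi$ on $Z$ by setting
$\chi:={\bf 1}\{z(0)>0\}$ along each inner trajectory $z(\cdot)$, and
$\chi(s,z):={\bf 1}\{\re z>0\}$ at all the other points. This function is locally
constant on $Z$.

Next we introduce the contours of integration. A {\em contour\/} $\cc$ is the sum,
in the sense of chains, of the segment from $-i$ to $i$ and a cycle in
$\Delta\cap\{|\im z|<1/2\}$. Close $\cc$ by the broken line with the vertices
$i,\,g+i,\,g-i,\,-i$, and let $\iota(\cc,z)$ be the number of clockwise turns of
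the resulting cycle around $z$. For the segment itself, denoted by $\cc_0$, we have
$\iota(\cc_0,z)={\bf 1}\{\re z>0\}$ at all the zeros off the imaginary axis. If
$D(\be,\cdot)$ does not vanish on $\cc$, put
$$
\ic(D,\cc;\be):=\frac{\f(i)}{\pi i}\ln D(\be,i)
-\frac1{2\pi i}\int_{\cc}\f(z)\,\frac{\partial_zD(\be,z)}{D(\be,z)}\,dz .
$$
Here $\ln D(\be,i)$ is the branch which is holomorphic in $V$ and real on
$V\cap\R$. By the residue theorem,
\begin{equation}
\ic(D,\cc';\be)-\ic(D,\cc;\be)=\sum_{z:\,D(\be,z)=0}\f(z)
\bigl[\iota(\cc',z)-\iota(\cc,z)\bigr],
\label{res}
\end{equation}
the zeros being counted with their multiplicities. For real $\be$, using
Lemma~\ref{L3}, \eqref{nz} and integration by parts, we get
$$
\ec_A(\be)=\frac1{2\pi i}\int_{\cc_0}\f'(z)\ln D_A(\be,z)\,dz=\ic(D_A,\cc_0;\be).
$$

Say that $\cc$ {\em suits\/} $s$ if it avoids the zeros of $D(\g(s),\cdot)$ and
$\iota(\cc,z)=\chi(s,z)$ at each of them. Such a contour exists: indent $\cc_0$
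around the zeros lying on it, and add small circles around the finitely many zeros
at which the index is wrong. As $\chi$ is locally constant, a contour which suits
$s$ suits all the nearby values as well. Also, $\cc_0$ suits $s=0$. Hence there
are points $0=s_0<\dots<s_m=1$ and contours $\cc_1,\dots,\cc_m$ such that $\cc_q$
suits all $s\in[s_{q-1},s_q]$.

For $0\le q<m$, let $\mathcal K_q$ be the compact subset of $\Delta$ formed by
$\cc_q$, $\cc_{q+1}$ and the points at which their indices differ. It contains no
zeros of $D(\g(s_q),\cdot)$. Consequently, there are a neighbourhood $\mathcal O$
of $D$ in $\dc_{3N}$ and a $\varrho>0$ such that the functions $D'\in\mathcal O$
are uniformly bounded away from zero in two situations: on $\cc_q$, when $\be$ is
within $\varrho$ of $\g([s_{q-1},s_q])$, and on $\mathcal K_q$, when $\be$ is
within $\varrho$ of $\g(s_q)$. In view of the first one, the functions
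$\ic(D',\cc_q;\cdot)$ are holomorphic and uniformly bounded near the respective
arcs. In view of the second one and \eqref{res}, consecutive functions coincide
near $\g(s_q)$. So they provide an analytic continuation of $\ic(D',\cc_0;\cdot)$
along $\g$, uniformly in $D'\in\mathcal O$. By (b), finitely many of the
neighbourhoods $\mathcal O$ cover $\dc_{3N}$. This proves~(i).

To prove (ii), carry out the above construction for $D=D_A$. By \eqref{res},
$$
\widetilde\ec_A(\be_1)-\ec_A(\be_1)
=\sum_{z:\,D_A(\be_1,z)=0}\f(z)\bigl[\chi(1,z)-{\bf 1}\{z>0\}\bigr].
$$
The zeros here are real and non-zero, and $\f(z)$ has the sign of $z$. So each
term equals either $0$ or $-|\f(z)|$. A trajectory with $z(1)=-z(0)$ is inner, and
its endpoint gives a term of the second kind.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}]
Suppose that all the $c_n$ extend to a disc centred at $\be_0$. Take $R$ from
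Lemma~\ref{L4}, and $N$ so large that Lemmas~\ref{L4} and~\ref{L6} apply and the
disc contains $\{|\be-\be_0|\le2R/N\}$. Let $\g$ be the loop given by
Lemma~\ref{L4} for the set $\Sigma$ from (c). By Lemma~\ref{L6}, the numbers
$$
d_A:=\ec_A(\be_1)-\widetilde\ec_A(\be_1),\qquad|A|\le3N,
$$
are non-negative and not all zero. They are translation invariant, and
$d_\emptyset=0$. Let $n\ge1$ be the least size of a configuration with $d_A>0$.

We claim that the series \eqref{cl} for $c_n$ can be continued along $\g$ term by
term. By Lemma~\ref{L6}(i), the elements of the functions $\Phi_A$, $|A|=n$, are
uniformly bounded in discs of radius $\varrho$, which we may take to lie in $V$.
On the real diameter of the first disc they are $O(e^{-c\diam A})$. By the
two-constants theorem, the same bound with a smaller $c$ holds in the concentric
disc of radius $\varrho/2$. Now move along $\g$ in finitely many steps of length
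at most $\varrho/4$, applying Hadamard's three circles theorem at each step. This
gives a bound of the same form in all the successive discs of radius $\varrho/2$.
The number of terms in \eqref{cl} with a given diameter grows polynomially, so the
series converges uniformly in each of these discs, and the claim follows.

The continuation of $c_n$ along $\g$ returns to its initial value. On the other
hand, by the choice of $n$, the value $\Phi_A(\be_1)$ decreases by exactly $d_A$
when $|A|=n$. Therefore
$$
\sum_{A:\,|A|=n,\ \min A=0}\nu(A)\,d_A=0 .
$$
This is impossible, since all the terms are non-negative and one of them is
positive. Theorem~\ref{T2} is proved.
\end{proof}

\subsection{The singular set of the free energy}

Denote by $\operatorname{Sing}(\mu)$ the closed set of all $\be>0$ at which
$F_\mu$ is not real analytic. By Lemma~\ref{L1}, this is also the singular set of
$f_\mu$ for the planar model and that of $e_\mu$ for the quantum chain. Recall that
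a Borel set is {\em polar\/} if its logarithmic capacity is zero. Polar sets have
Hausdorff dimension zero, and countable unions of them are polar. We can now state
our main result.

\begin{theo}
\label{T3}
Let $0<J_-<J_+<\infty$ and $K>0$ be arbitrary. For both models the following
assertions hold.

{\rm(i)} For all $p\in(0,1)$ outside a polar set,
$$
\operatorname{Sing}\bigl((1-p)\de_{J_-}+p\de_{J_+}\bigr)=\gc .
$$

{\rm(ii)} Let $\mathcal J$ be a finite set with the least element $J_-$ and the
greatest element $J_+$. Then $\operatorname{Sing}(\mu)=\gc$ for Lebesgue almost
every law $\mu$ on $\mathcal J$.
\end{theo}

\begin{rema}
The theorem should be compared with Corollary~\ref{C1}. In the rectangle
$(0,1)\times\gc$, the free energy is analytic in the concentration everywhere off
the critical curve, while for almost every concentration it is analytic in the
temperature nowhere. The continuum approximation studied in \cite{MW,CGG} does not
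show this behaviour.
\end{rema}

\begin{rema}
The passage from Theorem~\ref{T2} to Theorem~\ref{T3} follows the method of
Bernstein and Siciak for separately analytic functions~\cite{Si}. Polar sets of
parameters were used in a similar way by P\'erez-Marco~\cite{PM} to prove
generic divergence results in dynamics. The method does not identify the
exceptional set, and so gives no information on a prescribed value such as
$p=1/2$.
\end{rema}

We will use two classical facts. For a continuous function $F$ on
$I=[\be_0-r,\be_0+r]$, denote its Chebyshev coefficients by
$$
t_k(F):=\frac2\pi\int_0^\pi F(\be_0+r\cos x)\cos kx\,dx,\qquad k\ge0 .
$$
Bernstein's theorem states that $F$ is analytic at all points of $I$ if and only
if $\limsup_k k^{-1}\ln|t_k(F)|<0$. Moreover, a bound $|t_k(F)|\le Ce^{-ck}$
implies that $F$ extends to an ellipse around $I$ depending only on $c$ and $I$,
and conversely, the bounds in either direction being uniform.

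The second fact combines the Brelot--Cartan theorem and Hartogs' lemma
(Theorem~3.4.3 in~\cite{Ra}). Let $u_k\le0$ be subharmonic functions in a domain
$U$ (the constant $-\infty$ is allowed), let $u:=\limsup_k u_k$, and let $u^*$ be
the upper semicontinuous regularization of $u$. Then $u^*$ is subharmonic and
$u=u^*$ outside a polar set. If $u\le-c$ on an open subset, then
$\max\{u_k,-c\}\to-c$ locally uniformly there.

\begin{proof}[Proof of Theorem~\ref{T3}]
Let $I$, $J_*$, $\nu$ and $\mu_p$ be as in Subsection~\ref{Sec22}. Let
$p_1\in(0,1]$ be such that the drift of $\mu_{p_1}$ has the sign of
$\xi(J_*,\cdot)$ throughout $I$. We first show that
\begin{equation}
\bigl\{p\in[0,p_1]:\ \operatorname{Sing}(\mu_p)\cap I=\emptyset\bigr\}
\quad\text{is contained in a polar set.}
\label{pol}
\end{equation}
By Theorem~\ref{T1}, applied to $\de_{J_*}$ and $\mu_{p_1}$, the coefficients
$t_k(p):=t_k(F_{\mu_p})$ extend holomorphically to an ellipse $U\supset[0,p_1]$
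and are bounded there by a common constant $C$. Put
$u_k(p):=k^{-1}\ln|t_k(p)/C|$, $k\ge1$.

Assume that $u^*(0)<0$. Then $u\le-2c<0$ near the origin, and so
$|t_k(p)|\le Ce^{-ck}$ for all large $k$, uniformly in some disc $|p|\le p_0$. By
\eqref{vir}, $t_k(c_n)$ is the $n$th Taylor coefficient of $t_k(p)$. Cauchy's
inequality gives $|t_k(c_n)|\le Cp_0^{-n}e^{-ck}$, with the same $c$ for all $n$.
Thus all the $c_n$ extend to a common ellipse around $I$, which contradicts
Theorem~\ref{T2}.

So $u^*(0)=0$, and $u^*\equiv0$ in $U$ by the maximum principle. Hence
$\limsup_kk^{-1}\ln|t_k(p)|=0$ outside a polar set, and \eqref{pol} follows from
Bernstein's theorem.

Let $\mathcal N_-$ be the set of the laws $\mu$ with support $\mathcal J$ for which
there is a compact interval $I$ in the interior of $\gc$, with rational endpoints,
such that $m_\mu<0$ on $I$ and $\operatorname{Sing}(\mu)\cap I=\emptyset$. Define
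$\mathcal N_+$ in the same way with $m_\mu>0$. By Bernstein's theorem and the
continuity in Lemma~\ref{L1}, both sets are Borel. Now $m_\mu$ has only one zero,
and $\operatorname{Sing}(\mu)$ is a closed subset of $\gc$ by Lemma~\ref{L1}.
Therefore $\operatorname{Sing}(\mu)=\gc$ for every law with support $\mathcal J$
outside $\mathcal N_-\cup\mathcal N_+$.

Apply \eqref{pol} with $J_*=J_-$ and take the union over rational $I$ and $p_1$.
We see that, for every law $\nu$ with support $\mathcal J\setminus\{J_-\}$, the
set of $p\in(0,1)$ with $(1-p)\de_{J_-}+p\nu\in\mathcal N_-$ is polar. The choice
$J_*=J_+$ gives the analogous statement for $\mathcal N_+$. For
$\mathcal J=\{J_-,J_+\}$ this proves (i). In general, the pair $(p,\nu)$ provides
smooth coordinates on the open simplex of laws, so $\mathcal N_\pm$ are null sets
by Fubini's theorem. This proves (ii).
\end{proof}

The effect is not caused by the atoms of $\mu$, as the next assertion shows.

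\begin{coro}
\label{C2}
In the complete metric space of probability densities on $[J_-,J_+]$ with the
$L^1$ distance, the laws with $\operatorname{Sing}(\mu)=\gc$ form a dense $G_\de$
set.
\end{coro}

\begin{proof}
For a compact interval $I$ in the interior of $\gc$, let $\mathcal X(I,C)$ be the
set of all laws on $[J_-,J_+]$ such that $|t_k(F_\mu)|\le Ce^{-k/C}$ for all $k$.
It is weakly closed by Lemma~\ref{L1}. The laws with
$\operatorname{Sing}(\mu)\ne\gc$ form the union of these sets over rational $I$ and
$C$. By Baire's theorem, it suffices to show that no $\mathcal X(I,C)$ contains a
ball of densities.

Suppose that it contains the closed ball of radius $2r_0<2$ centred at $\mu_0$.
Shrinking $I$ and increasing $C$, we may assume that $|m_{\mu_0}|\ge2m_0>0$ on $I$.
Let this drift be negative, the other case being symmetric. Take any absolutely
continuous law $\mu_1$ with $m_{\mu_1}\le-m_0$ on $I$, and put
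$\mu_p:=(1-p)\mu_0+p\mu_1$. By Theorem~\ref{T1}, the functions $t_k(F_{\mu_p})$ are
holomorphic and uniformly bounded in a fixed ellipse around $[0,1]$. For
$p\in[0,r_0]$ they are bounded by $Ce^{-k/C}$. The two-constants theorem, applied
at $p=1$, shows that $\mu_1\in\mathcal X(I,C')$, where $C'$ does not depend on
$\mu_1$. Since $\xi(J_-,\cdot)\le m_{\mu_0}\le-2m_0$ on $I$, the laws
$(1-p)\de_{J_-}+p\de_{J_+}$ with small $p$ are weak limits of such $\mu_1$. So all
of them belong to $\mathcal X(I,C')$, which contradicts Theorem~\ref{T3}(i).
\end{proof}

\end{document}
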